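\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{euscript}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\O}{\mathbb{O}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}^\vee}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Gr}{{\EuScript Gr}}
\newcommand{\Fl}{{\EuScript Fl}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\Sm}{\mathsf{Sm}}
\newcommand{\Sat}{\mathsf{Sat}}
\newcommand{\IC}{\mathsf{IC}}
\newcommand{\IW}{\mathrm{IW}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Wf}{W_{\mathrm{f}}}
\newcommand{\fW}{{}^{\mathrm{f}}W}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\cB}{\mathscr{B}}
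\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cZ}{\mathscr{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Integral Hecke category actions on all blocks]{Integral Hecke category actions on all blocks via Smith--Treumann theory}
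\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a split simply connected semisimple group scheme over $\Z_\ell$, where $\ell$ is any prime (for $\ell=2$ we adjoin a cube root of unity). We construct an action of the loop rotation equivariant singular Hecke $2$-category on the blocks of $\Rep(\bG)$ and of its base changes. The action contains every translation functor, and the null root acts as $\ell$. This extends theorems of Bezrukavnikov--Riche and Ciappara, which concern the principal block over a field of characteristic above the Coxeter number. As an application, for a fixed alcove and large $\ell$, we show that the layers of the Jantzen filtration of a Weyl module are given by inverse parabolic Kazhdan--Lusztig polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Translation functors are the basic tool for comparing representations of a reductive group in characteristic $\ell$. Their effect on characters is classical, but the finer structure of the category of representations depends on the natural transformations between them. Riche--Williamson \cite{rw} conjectured that, when $\ell$ exceeds the Coxeter number $h$, these are governed by the diagrammatic Hecke category of \cite{ew}: that category should act on the principal block through wall-crossing functors. They proved this for $\mathrm{GL}_n$. The Kac--Moody methods available in type $A$ also reach singular blocks; see Elias--Losev \cite{el}. For general groups, the situation is as follows.
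\begin{enumerate}
\item The conjecture was proved by Bezrukavnikov--Riche \cite{br}, using Harish-Chandra bimodules, and by Ciappara \cite{ci}, using the Smith--Treumann theory of \cite{tr,ll,st}. Both theorems are about the principal block, over a field, with $\ell>h$. The bimodule method has since been developed in \cite{lo}, and for quantum groups in \cite{vu}.
\item Over a field of any characteristic, Riche--Williamson \cite{st} described the tilting modules in each block by parity sheaves on a partial affine flag variety. Their theorem is an equivalence of additive categories, one block at a time.
\item Achar--Sobaje \cite{as} studied the interaction of Smith localisation with convolution, over a field of good characteristic, and applied it to Steinberg quotients.
\end{enumerate}

We remove all three restrictions in (1). Let $\ell$ be any prime, let $\O$ be the Witt ring of a finite field $\bk\ne\F_2$ of characteristic $\ell$, and let $\bG$ be split, semisimple and simply connected over $\O$. The blocks $\Rep_\lambda(\bG)$ are indexed by the weights $\lambda$ in a closed alcove, and each $\lambda$ determines a partial affine flag variety $\Fl_\lambda$ on the Langlands dual side. Equivariant even complexes on these varieties form the \emph{singular Hecke $2$-category} $\cS$. It is linear over $\O[\delta]$, where the null root $\delta$ is the equivariant parameter for loop rotation.

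Our main result is that $\cS$ acts by exact functors on the categories $\Rep_\lambda(\bG_A)$, for every noetherian $\O$-algebra $A$. Every translation functor is the action of an explicit $1$-morphism, and \emph{$\delta$ acts as multiplication by $\ell$}. The action comes with equivalences
\begin{equation}\label{introeq}
\Tilt_\lambda(\bG)\cong\cM_\lambda|_{\delta=\ell},
\end{equation}
where $\cM_\lambda$ is the category of loop rotation equivariant even Iwahori--Whittaker complexes on $\Fl_\lambda$. For $\ell>h$ we obtain an action of the diagrammatic Hecke category on the principal block over $\Z_\ell$, or over $\Z/\ell^n$. Taking $A=\bk$ recovers the main theorem of \cite{ci}. The null root cannot be dispensed with: the realisation with $\delta=0$, used in \cite{rw,br}, acts with the expected adjunctions only if $\ell=0$ in $A$.

The Jantzen filtration of a Weyl module and the Andersen filtration attached to a tilting module are defined using forms over $\Z_\ell$. By \eqref{introeq}, the Andersen filtration is computed for every $\ell$ by setting $\delta=\ell$ in a local intersection form. With the hard Lefschetz theorem, this shows that for a fixed alcove and large $\ell$ the layers of both filtrations are given by Kazhdan--Lusztig combinatorics. Such formulas have long been expected \cite{an87,an97}; see \cite{sh,bf} for quantum groups. We do not know an earlier proof for the $\ell$-adic filtrations in general type.

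Our starting point is the strategy of \cite{st}: realise $\Rep(\bG)$ by Iwahori--Whittaker sheaves on an affine Grassmannian $\Gr$ \cite{bgmrr}, and restrict to the fixed points
\[
\Gr^\varpi=\bigsqcup_\lambda\Fl_\lambda
\]
of the group $\varpi\subseteq\Gm$ of $\ell$-th roots of unity. Instead of killing $\varpi$-perfect complexes, we set the equivariant parameter $\hbar$ of $\Gm$ equal to $1$. Restriction to $\Gr^\varpi$ then becomes an equivalence, even with coefficients in $\O$. On the fixed points, $\Gm$ acts through its $\ell$-th power map, so that $\delta=\ell\hbar$. This explains the specialisation in \eqref{introeq}. The idea of viewing the antispherical category as a family over $\Z[\delta]$, to be studied by equivariant localisation, is due to Williamson \cite{wi}. The idea of computing a translation functor from the fixed points of a convolution correspondence is due to Ciappara \cite{ci}, who treats translation between a regular and a subregular weight. We restrict the whole convolution kernel, which handles all pairs of weights at once. Exactness needs a separate argument, because for small $\ell$ the translation functors need not generate $\cS$.

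Three limitations should be noted. For $\ell=2$ we require $\bk\ne\F_2$. The $2$-category $\cS$ is defined geometrically, and we use generators and relations only for regular blocks with $\ell>h$. Finally, the lower bound on $\ell$ in the application to Kazhdan--Lusztig polynomials is not explicit and depends on the alcove.

Sections \ref{sec:alg} and \ref{sec:geo} collect the algebra and geometry that we need. Section \ref{sec:asm} defines $\cS$ and its action on the categories $\cM_\lambda$, and Section \ref{sec:sm} develops Smith theory over $\O$. In Section \ref{sec:bri} we pass to representations and arrive at the main results (Theorems \ref{main} and \ref{final}). Section \ref{sec:fil} treats the filtrations (Theorems \ref{andersen} and \ref{jantzen}).

\section{Algebraic preliminaries}\label{sec:alg}

\subsection{Notation}
Let $\bk\neq\F_2$ be a finite field of characteristic $\ell$, let $\O=W(\bk)$, and let $\K=\O[1/\ell]$. For odd $\ell$ one may take $\O=\Z_\ell$. Choose a prime $p$ dividing $|\bk^\times|$, so that $\O$ contains a non-trivial $p$-th root of unity. Varieties are defined over $\F=\overline{\F}_p$. Sheaves are \'etale, with coefficients in $\O$ unless otherwise stated; functors on them are derived, and Tate twists are trivialised. Objects of a derived category on an ind-variety have finite-dimensional support. We put $\Hom^\bullet(F,F')=\bigoplus_n\Hom(F,F'[n])$. By a $2$-category we mean a bicategory, and by an action a pseudofunctor to categories.

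\subsection{Specialisation of categories}
\begin{defn}
Let $\mathcal C$ be a full subcategory of an equivariant derived category, stable under $[\pm2]$. Let $x$ be a class of degree $2$ in the equivariant cohomology of a point, and let $c\in\O$. The category $\mathcal C|_{x=c}$ has the same objects as $\mathcal C$, and its morphisms from $F$ to $F'$ are the elements of
\[
\Big(\bigoplus_{n\in\Z}\Hom_{\mathcal C}(F,F'[2n])\Big)\otimes_{\O[x]}\O[x]/(x-c).
\]
\end{defn}
There is a tautological isomorphism $F\cong F[2]$ in $\mathcal C|_{x=c}$. Functors which commute with $[2]$ and with $x$ descend to the specialisations. If $c=1$, the morphism space above is $\varinjlim_n\Hom(F,F'[2n])$, with transition maps given by $x$. In that case distinguished triangles still give long exact sequences of morphism spaces.

\subsection{Roots and Weyl groups}
Let $G$ be an adjoint semisimple group over $\F$, with a maximal torus, coweight lattice $\bX$, roots $\Phi\supseteq\Phi_+$, and Weyl group $\Wf$ with longest element $w_0$. Let $U^+$ and $U$ be the maximal unipotent subgroups attached to $\Phi_+$ and $-\Phi_+$. Write $\rho^\vee$ for the half sum of the positive coroots and $\bX_{++}$ for the set of strictly dominant coweights. Put $d_\nu=\sum_{\alpha\in\Phi_+}\langle\alpha,\nu\rangle$; its parity depends only on $\nu$ modulo $\Z\Phi^\vee$.

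The affine Weyl group $W=\Wf\ltimes\Z\Phi^\vee$ acts on $\bX$ by $(wt_\eta)\bx\nu=w(\nu+\ell\eta)$. The set
\[
\Lambda=\{\lambda\in\bX: 0\le\langle\alpha,\lambda\rangle\le\ell\text{ for all }\alpha\in\Phi_+\}
\]
of coweights in the closed fundamental alcove is a fundamental domain. Let $S$ be the set of reflections in the walls of this alcove. The stabiliser $W_\lambda$ of $\lambda\in\Lambda$ is generated by $S\cap W_\lambda$, and $\lambda$ is \emph{regular} if $W_\lambda=1$. Let $\fW$ be the set of $w\in W$ which are minimal in $\Wf w$. Fix a $\Wf$-invariant Euclidean norm on $\bX\otimes\mathbb R$. The following is a form of \cite[Lemma II.7.7]{jan}.

\begin{lem}\label{dist}
Let $\lambda,\mu\in\Lambda$ and $\mu'\in W\bx\mu$. If $\|\mu'-\lambda\|\le\|\mu-\lambda\|$, then $\mu'\in W_\lambda\bx\mu$.
\end{lem}
\begin{proof}
If $\mu'\ne\mu$, the wall of some $s\in S$ strictly separates $\mu'$ from the open alcove. Replacing $\mu'$ by $s\bx\mu'$ decreases the distance to a fixed interior point, so finitely many such steps lead to $\mu$. No step increases the distance to $\lambda$, and a step decreases it unless $s$ fixes $\lambda$. By hypothesis, therefore, every reflection used lies in $W_\lambda$.
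\end{proof}

\subsection{Blocks, translations, and tilting objects}
Let $\bG$ be the split group scheme over $\O$ dual to $G$. From now on, $A$ denotes a commutative noetherian $\O$-algebra, and $\Rep(\bG_A)$ is the category of $\bG_A$-modules which are finitely generated over $A$.

We build the $\rho$-shift into the notation. For $\nu\in\bX_{++}$, let $\Delta_\nu$, $\nabla_\nu$ and $\sT_\nu$ be the Weyl, induced and indecomposable tilting $\bG$-modules of highest weight $\nu-\rho^\vee$, and let $\sL_\nu$ be the simple $\bG_\bk$-module of that highest weight. We use the following standard facts; see \cite[Ch.~II.B, II.E]{jan}.
\begin{enumerate}
\item[(R1)] $\Ext^n(\Delta_\nu,\nabla_{\nu'})$ is $\O$ if $n=0$ and $\nu=\nu'$, and is zero otherwise. The $\Delta_\nu$ form an exceptional collection, as do the $\nabla_\nu$.
\item[(R2)] The ring $\End(\sT_\nu)$ is local, and $\sT_\nu$ reduces to the indecomposable tilting module over $\bk$. There are maps $\Delta_\nu\hookrightarrow\sT_\nu\twoheadrightarrow\nabla_\nu$ whose cokernel and kernel have a Weyl filtration and a good filtration, respectively. Tensor products preserve both kinds of filtration.
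\item[(R3)] A module with a Weyl filtration has a finite right resolution by tilting modules, whose cocycles have Weyl filtrations. The dual statement holds for good filtrations.
\item[(R4)] If $\xi=\nu-\rho^\vee$ is a maximal weight of $M\in\Rep(\bG)$, there are morphisms $\Delta_\nu\otimes M_\xi\to M\to\nabla_\nu\otimes M_\xi$ which are bijective in weight $\xi$.
\end{enumerate}
These imply that $K^b\Tilt(\bG)\cong D^b\Rep(\bG)$. Morphism spaces between tilting modules are free and commute with reduction modulo $\ell$. Hence the linkage principle over $\bk$ gives decompositions
\[
\Tilt(\bG)=\bigoplus_{\lambda\in\Lambda}\Tilt_\lambda(\bG),\qquad \Rep(\bG)=\bigoplus_{\lambda\in\Lambda}\Rep_\lambda(\bG),
\]
in which $\sT_\nu$, $\Delta_\nu$ and $\nabla_\nu$ belong to the summand with $\nu\in W\bx\lambda$. We call the summands \emph{blocks}, although they may decompose further. Every $\bG$-module is the union of its finitely generated submodules, so we obtain blocks $\Rep_\lambda(\bG_A)$ and projections $\pr_\lambda$ for all $A$.

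For $\lambda,\mu\in\Lambda$, let $\gamma$ be the dominant element of $\Wf(\mu-\lambda)$. The \emph{translation functor} is
\begin{equation}\label{transl}
T_\lambda^\mu=\pr_\mu\big((-)\otimes_\O\sT_{\gamma+\rho^\vee}\big):\Rep_\lambda(\bG_A)\to\Rep_\mu(\bG_A).
\end{equation}
Over a field of characteristic $\ell$, this is the usual translation from $\lambda-\rho^\vee$ to $\mu-\rho^\vee$ \cite[\S II.7.6]{jan}.

An $\O$-linear functor $\Theta:\Tilt_\lambda(\bG)\to\Tilt_\mu(\bG)$ extends to homotopy categories, hence to a functor $D^b\Rep_\lambda(\bG)\to D^b\Rep_\mu(\bG)$, again written $\Theta$. Call $\Theta$ \emph{admissible} if all the complexes
\[
\RHom(\Theta\Delta_\nu,\nabla_\kappa)\quad\text{and}\quad\RHom(\Delta_\kappa,\Theta\nabla_\nu)
\]
have free cohomology concentrated in degree $0$.

\begin{lem}\label{extend}
An admissible functor $\Theta$ induces an exact $A$-linear functor $\Rep_\lambda(\bG_A)\to\Rep_\mu(\bG_A)$ for every $A$. For $A=\O$, this functor preserves Weyl filtrations and good filtrations. The construction is compatible with composition and natural transformations, and it recovers $T_\lambda^\mu$ from its restriction to $\Tilt_\lambda(\bG)$.
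\end{lem}
\begin{proof}
By (R1), any $X\in D^b\Rep(\bG)$ is an iterated extension of objects $\Delta_\kappa\otimes C_\kappa$, for distinct $\kappa$, where $C_\kappa$ is the perfect complex dual to $\RHom(X,\nabla_\kappa)$. So $\Theta\Delta_\nu$ is a module with a Weyl filtration. Similarly, $\Theta\nabla_\nu$ is a module with a good filtration. Both are free over $\O$. Taking cones of powers of $\ell$, we see that $\Theta(\Delta_\nu\otimes C)$ and $\Theta(\nabla_\nu\otimes C)$ lie in degree $0$ for every finitely generated $\O$-module $C$.

We show that $\Theta M$ lies in degree $0$ for all $M\in\Rep_\lambda(\bG)$, by induction on the number of dominant weights bounded above by a weight of $M$. The inductive hypothesis applies to the kernels and cokernels of the two maps in (R4). The first map then shows that $\Theta M\in D^{\le0}$, and the second that $\Theta M\in D^{\ge0}$.

Thus $\Theta$ restricts to an exact functor on $\Rep_\lambda(\bG)$. Extend it by filtered colimits to all $\bG$-modules in the block; it remains exact. A $\bG_A$-module is a $\bG$-module $M$ with an $\O$-algebra map $A\to\End_\bG(M)$, so $\Theta$ also acts on $\bG_A$-modules. If $M$ is finitely generated over $A$, it is a quotient of $A\otimes V$ for some $V\in\Rep_\lambda(\bG)$, and then $\Theta M$ is a quotient of $A\otimes\Theta V$. Every step respects composition and natural transformations. The last claim holds because $T_\lambda^\mu$ is exact, preserves tilting modules, and commutes with filtered colimits.
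\end{proof}

\section{Geometric ingredients}\label{sec:geo}

\subsection{The affine Grassmannian and its fixed points}
Let $\Gr=LG/L^+G$ be the affine Grassmannian in the variable $z$, and put $L_\nu=z^\nu L^+G$. The group $\Gm$ acts by rotating $z$. Let $I_u^+\subseteq L^+G$ be the preimage of $U^+$, and put $\Gr_\nu=I_u^+\cdot L_\nu$ and $\Gr^\nu=L^+G\cdot L_\nu$.

Let $G_{\mathrm{sc}}$ be the simply connected cover of $G$, and let $\mathcal G$ be its loop group in the variable $t=z^\ell$. The group of rotations of $t$ is
\[
\Gamma=\Gm/\varpi,
\]
where $\varpi$ is the group of $\ell$-th roots of unity. Let $\mathcal I\subseteq\mathcal G$ be the Iwahori subgroup attached to the negative Borel subgroup, and let $\mathcal I_u^+\subseteq\mathcal G$ be the analogue of $I_u^+$. A subset $J\subseteq S$ generating a finite group determines a parahoric subgroup $\mathcal P_J\supseteq\mathcal I$ and a smooth proper map
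\[
q_J:\Fl=\mathcal G/\mathcal I\to\Fl_J=\mathcal G/\mathcal P_J.
\]
The orbits of $\mathcal I$, and those of $\mathcal I_u^+$, are affine spaces. The map $q_J$ sends each orbit onto an orbit, as a trivial fibration in affine spaces. We use the subscript $s$ when $J=\{s\}$, and the subscript $\lambda$ when $J=S\cap W_\lambda$.

\begin{prop}[{\cite[\S4]{st}}]\label{fixed}
The maps $i_\lambda:\Fl_\lambda\to\Gr$, $g\mathcal P_\lambda\mapsto gL_\lambda$, define a $\Gm$-equivariant universal homeomorphism $\bigsqcup_{\lambda\in\Lambda}\Fl_\lambda\to\Gr^\varpi$. For $\nu=w\bx\lambda$, it identifies the orbit $X_\nu=\mathcal I_u^+w\mathcal P_\lambda/\mathcal P_\lambda$ with $(\Gr_\nu)^\varpi$.
\end{prop}

In \cite{st} this is an isomorphism, whose source consists of the neutral components of flag varieties for $G$. Passing to $G_{\mathrm{sc}}$ replaces these by proper covers which are isomorphisms on every Schubert cell, and does not change the categories of \'etale sheaves. We therefore treat the $\Fl_\lambda$ as the components of $\Gr^\varpi$.

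Write $H^\bullet_{\Gm}(\pt)=\O[\hbar]$ and $H_\Gamma^\bullet(\pt)=\O[\delta]$, with generators of degree $2$. The quotient $\Gm\to\Gamma$ is the $\ell$-th power map, so we can choose the generators such that inflation is given by
\begin{equation}\label{infl}
\delta\mapsto\ell\hbar.
\end{equation}

\subsection{Iwahori--Whittaker categories and even complexes}\label{s:par}
Fix a homomorphism $U^+\to\mathbb G_{\mathrm a}$ restricting to an isomorphism on each simple root subgroup. Pulling back a non-trivial Artin--Schreier sheaf gives multiplicative local systems on $I_u^+$ and $\mathcal I_u^+$. A complex on $\Gr$ or $\Fl_J$ is \emph{Iwahori--Whittaker} if it is equivariant against this local system.

Let $(X,K)$ be one of the pairs $(\Gr,\Gm)$, $(\Fl_J,\Gm)$, $(\Fl_J,\Gamma)$. We write $D_{\IW,K}(X)\subseteq D^b_K(X)$ for the full subcategory of objects whose underlying complex is Iwahori--Whittaker. An orbit $j_x:X_x\hookrightarrow X$ of $I_u^+$ or $\mathcal I_u^+$ is \emph{relevant} if it carries a non-zero Iwahori--Whittaker local system. It then carries a unique one of rank one, $\cL_x$, and this is $K$-equivariant. The orbits $\Gr_\nu\subseteq\Gr$ and $X_\nu\subseteq\Fl_\lambda$ are relevant exactly when $\nu\in\bX_{++}$, and the local system on the first restricts to the one on the second. The orbit $X_w$ of $w\mathcal I\in\Fl$ is relevant exactly when $w\in\fW$. See \cite[\S11]{rw} and \cite[\S5]{st}.

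For relevant orbits, put $\cD_x=j_{x!}\cL_x$ and $\cN_x=j_{x*}\cL_x$, with no shift. On $\Gr$ we add a superscript $\Gr$. Since the orbits are affine spaces,
\begin{equation}\label{orth}
\Hom^\bullet_{D^b_K(X)}(\cD_x,\cN_y)=\begin{cases}H_K^\bullet(\pt)&\text{if }x=y,\\0&\text{otherwise.}\end{cases}
\end{equation}

A complex is \emph{$*$-even}, resp.\ \emph{$!$-even}, if its stalks, resp.\ costalks, at all $\F$-points have free cohomology concentrated in even degrees. It is \emph{even} if it is both. These conditions do not involve the equivariant structure. Because of \eqref{orth}, the theory of \cite[\S2]{jmw} applies to $D_{\IW,K}(X)$ and gives the following.
\begin{enumerate}
\item[(P1)] The $*$-even, resp.\ $!$-even, objects are the iterated extensions of even shifts of the $\cD_x$, resp.\ $\cN_x$. If $F$ is $*$-even and $F'$ is $!$-even, then $\Hom^\bullet(F,F')$ is free of finite rank over $H^\bullet_K(\pt)$ and lies in even degrees.
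\item[(P2)] The even objects form a Krull--Schmidt category. An indecomposable one is supported on the closure of a relevant orbit $X_x$ and restricts there to an even shift of $\cL_x$. The orbit and the shift determine it.
\end{enumerate}
The same statements hold in $D^b_{\mathcal I}(\Fl_J)$, for $\mathcal I$-orbits and constant local systems, with $H^\bullet_{\mathcal I}(\pt)$ in place of $H^\bullet_K(\pt)$.

\subsection{Convolution products}
An object $E\in D^b_{\mathcal P_J\rtimes\Gamma}(\Fl_{J'})$ determines a \emph{kernel} $\cK(E)$. This is the $\mathcal G\rtimes\Gamma$-equivariant complex on
$\Fl_J\times\Fl_{J'}\cong\mathcal G\times^{\mathcal P_J}\Fl_{J'}$
whose restriction to the fibre over the base point of $\Fl_J$ is $E$. We only use its restrictions over finite-dimensional subvarieties of the first factor. Convolution is given by
\begin{equation}\label{conv}
F\star E=p_{2*}\big(p_1^*F\otimes\cK(E)\big),
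\end{equation}
where $p_1,p_2$ are the projections. It is coherently associative and $\O[\delta]$-bilinear, and it preserves any equivariance or Iwahori--Whittaker condition on $F$. It is defined for $\Gamma$-equivariant and for $\Gm$-equivariant $F$, compatibly with inflation. Formula \eqref{conv} also describes the action of $D^b_{L^+G\rtimes\Gm}(\Gr)$ on $D^b_{\Gm}(\Gr)$.

Let $\cB_s$ be the constant sheaf on $\mathcal P_s/\mathcal I\subseteq\Fl$. For $F$ on $\Fl$ and $E'$ an $\mathcal I$-equivariant complex on $\Fl$, base change and the projection formula give
\begin{equation}\label{convid}
\begin{gathered}
F\star\cB_s\cong q_s^*q_{s*}F,\qquad F\star q_{J'*}E'\cong q_{J'*}(F\star E'),\\
(q_{J*}F)\star E\cong F\star\mathsf{For}(E),
\end{gathered}
\end{equation}
where $\mathsf{For}$ restricts equivariance from $\mathcal P_J$ to $\mathcal I$.

\subsection{Geometric Satake equivalence}
Both parts of the next theorem are proved in the cited sources with coefficients in $\O$.

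\begin{thm}\label{satake}
\leavevmode
\begin{enumerate}
\item \cite{mv} There is an equivalence $\Sat$ from $\Rep(\bG)$ to the category of $L^+G$-equivariant perverse sheaves on $\Gr$, and all such sheaves are $L^+G\rtimes\Gm$-equivariant. For $\O$-free modules there are natural isomorphisms $\Sat(V\otimes V')\cong\Sat(V)\star\Sat(V')$. For dominant $\gamma$, the sheaf $\Sat(\sT_{\gamma+\rho^\vee})$ is supported on $\overline{\Gr^\gamma}$ and restricts to $\underline{\O}[d_\gamma]$ on $\Gr^\gamma$.
\item \cite[Thm.~3.9 and its proof]{bgmrr} The functor $\Sat_\IW=\cD^\Gr_{\rho^\vee}[d_{\rho^\vee}]\star\Sat(-)$ is an equivalence from $\Rep(\bG)$ to the category of Iwahori--Whittaker perverse sheaves on $\Gr$. It sends $\Delta_\nu$ to $\cD^\Gr_\nu[d_\nu]$ and $\nabla_\nu$ to $\cN_\nu^\Gr[d_\nu]$.
\end{enumerate}
\end{thm}

By (1), we may regard $\Sat_\IW$ as a functor to $D_{\IW,\Gm}(\Gr)$. Forgetting equivariance for a connected group is fully faithful on perverse sheaves. Hence this functor is still fully faithful, and the isomorphisms in (2) are equivariant.

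\section{The singular antispherical module}\label{sec:asm}

\subsection{Preservation of evenness}
When $\ell$ is a torsion prime, $H^\bullet_{\mathcal P_J}(\pt)$ need not be even, and the theory of parity sheaves does not apply $\mathcal P_J$-equivariantly. We avoid this difficulty by arguing on $\Fl$. In this subsection, the complexes $F$ may be either Iwahori--Whittaker or $\mathcal I$-equivariant.

\begin{lem}\label{pushpull}
If $F$ is $*$-even, resp.\ $!$-even, then so is its image under $q_J^*$ or $q_{J*}$.
\end{lem}
\begin{proof}
For $q_J^*$ this follows from smoothness. For $q_{J*}=q_{J!}$, it suffices by (P1) to treat $\cD_w$ and $\cN_w$. Let $X_x=q_J(X_w)$, and let $e$ be the dimension of the fibres of $X_w\to X_x$. If $X_x$ is not relevant, both direct images vanish. Otherwise $\cL_w$ is the pullback of $\cL_x$, so $q_{J!}\cD_w\cong\cD_x[-2e]$ and $q_{J*}\cN_w\cong\cN_x$.
\end{proof}

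The closure of $X_1\subseteq\Fl$ is the finite flag variety, which contains no other relevant orbit. So $\cE_1=\cD_1=\cN_1$ is even, and $q_{s*}\cE_1=0$ for $s\in S\cap\Wf$. For an expression $\underline w=(s_1,\dots,s_n)$ in $S$, put
\[
\cB_{\underline w}=\cB_{s_1}\star\dots\star\cB_{s_n},\qquad\cE(\underline w)=\cE_1\star\cB_{\underline w}.
\]
These complexes are even, by \eqref{convid} and Lemma \ref{pushpull}.

\begin{lem}\label{exist}
\leavevmode
\begin{enumerate}
\item For each relevant orbit $X_x\subseteq\Fl_J$, there is an indecomposable even object $\cE_x\in D_{\IW,\Gamma}(\Fl_J)$ supported on $\overline{X_x}$ and restricting to $\cL_x$.
\item Every even object of $D^b_{\mathcal I}(\Fl_J)$ is a summand of a sum of even shifts of objects $q_{J*}\cB_{\underline w}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\underline w$ be a reduced expression of $w\in\fW$. Its initial segments also lie in $\fW$, and induction on the length shows that $\cE(\underline w)$ is supported on $\overline{X_w}$ and restricts to $\cL_w$. Given $x$, let $X_w$ be the smallest orbit in $q_J^{-1}(X_x)$. It is closed in this preimage and maps isomorphically to $X_x$, so it is relevant. Then $q_{J*}\cE(\underline w)$ is even, is supported on $\overline{X_x}$, and restricts to $\cL_x$. One of its summands is the required $\cE_x$. The same construction with $\cB_{\underline w}$ produces an indecomposable even object for each $\mathcal I$-orbit, so (2) follows from (P2).
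\end{proof}

\begin{prop}\label{conveven}
Let $E\in D^b_{\mathcal P_J\rtimes\Gamma}(\Fl_{J'})$ be even. If $F$ is a $*$-even, resp.\ $!$-even, complex on $\Fl_J$, then so is $F\star E$.
\end{prop}
\begin{proof}
By (P1), we may assume that $F$ is $\cD_x$, resp.\ $\cN_x$, and we may forget loop rotation. Then $F=q_{J*}F'$, where $F'$ is $\cD_w$, resp.\ $\cN_w$, for the smallest orbit $X_w$ above $X_x$. By \eqref{convid} we have $F\star E\cong F'\star\mathsf{For}(E)$. By Lemma \ref{exist}(2), this is a summand of a sum of even shifts of objects $q_{J'*}(F'\star\cB_{\underline y})$. These are obtained from $F'$ by applying the functors in Lemma \ref{pushpull}.
\end{proof}

\subsection{The singular Hecke $2$-category}
\begin{defn}
The $2$-category $\cS$ has object set $\Lambda$. The category $\cS(\lambda,\mu)$ is the full subcategory of even objects in $D^b_{\mathcal P_\lambda\rtimes\Gamma}(\Fl_\mu)$, and composition is convolution. We write $\cB_\lambda^\mu\in\cS(\lambda,\mu)$ for the constant sheaf on the closed orbit $\mathcal P_\lambda\mathcal P_\mu/\mathcal P_\mu$, and $\cM_\lambda$ for the category of even objects in $D_{\IW,\Gamma}(\Fl_\lambda)$.
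\end{defn}

Proposition \ref{conveven} shows that $\cS$ is well defined and that it acts on the right on the categories $\cM_\lambda$. Convolution is $\O[\delta]$-bilinear, and even shifts introduce no signs. So specialising all morphism categories gives a $2$-category $\cS|_{\delta=\ell}$, which acts on the categories $\cM_\lambda|_{\delta=\ell}$. The next lemma adapts an argument from \cite[\S7]{st}.

\begin{lem}\label{local}
The endomorphism ring of $\cE_\nu$ in $\cM_\lambda|_{\delta=\ell}$ is local.
\end{lem}
\begin{proof}
Let $\mathsf E=\Hom^\bullet(\cE_\nu,\cE_\nu)$. The ring in question is $\mathsf E/(\delta-\ell)$, which is finite over $\O$ by (P1). It is therefore enough to show that its reduction $\mathsf E/(\delta,\ell)$ is local. This is a non-zero finite-dimensional graded $\bk$-algebra, whose degree $0$ part is a quotient of the local ring $\End(\cE_\nu)$. Such an algebra is local \cite[Thm.~3.1]{gg}.
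\end{proof}

\section{Smith theory with integral coefficients}\label{sec:sm}

\subsection{Smith categories}
For an ind-variety $X$ with an action of $\Gm$, put
\[
\Sm(X)=D^b_{\Gm}(X)|_{\hbar=1}.
\]
Shifts, tensor products, and direct and inverse images along equivariant maps all descend to these categories. The next statement is a version of the localisation theorem for circle actions; compare \cite{tr,wi}.

\begin{prop}\label{loc}
Let $X$ be $\Gr$, $\Gr\times\Gr$, or a $\Gm$-stable locally closed subvariety of one of these, and let $i_X:X^\varpi\hookrightarrow X$ be the inclusion.
\begin{enumerate}
\item For every $F$, the map $F\to i_{X*}i_X^*F$ is invertible in $\Sm(X)$. Hence $i_X^*:\Sm(X)\to\Sm(X^\varpi)$ is an equivalence.
\item For an equivariant map $f:X\to Y$ between such spaces, $i_Y^*f_*\cong f^\varpi_*i_X^*$ as functors on $\Sm(X)$.
\end{enumerate}
\end{prop}
\begin{proof}
We may replace $X$ by a stable closed subvariety of finite type which supports $F$. The lattice model, followed by the Pl\"ucker and Segre maps, embeds it equivariantly in a projective space. Choose homogeneous coordinates $x_k$ of weights $a_k$. The complement $j:X'\hookrightarrow X$ of $X^\varpi$ is covered by the finitely many stable open sets
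\[
\{x_kx_m\ne0\},\qquad a_k\not\equiv a_m\pmod\ell.
\]
On such a set, $x_k/x_m$ trivialises the equivariant line bundle given by the character $a_k-a_m$. So $(a_k-a_m)\hbar$ vanishes in its equivariant cohomology. As $a_k-a_m\in\O^\times$, so does $\hbar$. If there are $n$ sets in the cover, it follows that $\hbar^n=0$ in $H^\bullet_{\Gm}(X')$. Hence $\hbar^n$ kills $j_!j^*F$, and this object is zero in $\Sm(X)$. The long exact sequences for the triangle
\[
j_!j^*F\to F\to i_{X*}i_X^*F\xrightarrow{[1]}
\]
and Yoneda's lemma give (1), since $i_X^*i_{X*}\cong\id$. For (2), apply $i_Y^*f_*$ to the isomorphism in (1), and use $fi_X=i_Yf^\varpi$.
\end{proof}

\subsection{Filtered objects}
Fix $\lambda\in\Lambda$. The class of \emph{$\cD$-filtered} objects is the smallest class which contains $0$ and the $\cD_\nu$, and which is closed under extensions in $D^b_{\Gm}(\Fl_\lambda)$ and under isomorphisms in $\Sm(\Fl_\lambda)$. Define \emph{$\cN$-filtered} objects in the same way. By (P1), $*$-even Iwahori--Whittaker complexes are $\cD$-filtered, and $!$-even ones are $\cN$-filtered.

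\begin{lem}\label{filt}
Let $F$ be $\cD$-filtered and let $F'$ be $\cN$-filtered.
\begin{enumerate}
\item $\Hom_\Sm(F,F')$ is free of finite rank over $\O$, and $\Hom_\Sm(F,F'[1])=0$.
\item For $E\in\cS(\lambda,\mu)$, the object $F\star E$ is $\cD$-filtered and $F'\star E$ is $\cN$-filtered.
\end{enumerate}
\end{lem}
\begin{proof}
Both assertions are stable under extensions and under isomorphisms in $\Sm(\Fl_\lambda)$. For $F=\cD_\nu$ and $F'=\cN_{\nu'}$, they follow from \eqref{orth} and Proposition \ref{conveven}.
\end{proof}

\begin{prop}\label{inflation}
Inflation along $\Gm\to\Gamma$ induces fully faithful functors $\cM_\lambda|_{\delta=\ell}\to\Sm(\Fl_\lambda)$, which commute with convolution by $\cS$.
\end{prop}
\begin{proof}
For $F,F'\in D_{\IW,\Gamma}(\Fl_\lambda)$, consider the map
\[
\Hom^\bullet_{D^b_\Gamma}(F,F')\otimes_{\O[\delta]}\O[\hbar]\to\Hom^\bullet_{D^b_{\Gm}}(F,F').
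\]
It is bijective for $F=\cD_\nu$ and $F'=\cN_{\nu'}$, by \eqref{orth}. Suppose that $F$ is $*$-even and $F'$ is $!$-even. By (P1), the long exact sequences attached to their filtrations break into short exact sequences of free modules, and these stay exact after extension of scalars. So the map is bijective in this case too. Now set $\hbar=1$ and use \eqref{infl}.
\end{proof}

\section{Bridge to representation theory}\label{sec:bri}

\subsection{Blocks over $\O$}
For $\lambda\in\Lambda$, define
\[
\Psi_\lambda:\Rep_\lambda(\bG)\to\Sm(\Fl_\lambda),\qquad\Psi_\lambda(M)=i_\lambda^*\Sat_\IW(M)[-d_\lambda].
\]
Short exact sequences are sent to distinguished triangles of $D^b_{\Gm}(\Fl_\lambda)$. The next two propositions are integral versions of results in \cite[\S7]{st}.

\begin{prop}\label{ff}
Let $M,M'\in\Rep_\lambda(\bG)$ have a Weyl filtration and a good filtration, respectively.
\begin{enumerate}
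\item We have $\Psi_\lambda(\Delta_\nu)\cong\cD_\nu$ and $\Psi_\lambda(\nabla_\nu)\cong\cN_\nu$. Hence $\Psi_\lambda M$ is $\cD$-filtered and $\Psi_\lambda M'$ is $\cN$-filtered.
\item For $\mu\in\Lambda$ with $\mu\ne\lambda$, we have $i_\mu^*\Sat_\IW(M)=0$.
\item The map $\Hom_\bG(M,M')\to\Hom_\Sm(\Psi_\lambda M,\Psi_\lambda M')$ is bijective.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\nu\in W\bx\lambda$ be strictly dominant. Then $(\Gr_\nu)^\varpi=X_\nu$ lies in $\Fl_\lambda$, and $d_\nu-d_\lambda$ is even. The restriction of $\cD_\nu^\Gr$ to $\Gr^\varpi$ is $\cD_\nu$, by base change. The restriction of $\cN^\Gr_\nu$ is isomorphic to $\cN_\nu$ in the Smith category, by Proposition \ref{loc}(2). With Theorem \ref{satake}, this gives (1) and (2).

By Theorem \ref{satake} and \eqref{orth}, the $\O[\hbar]$-module $\Hom^\bullet(\Sat_\IW M,\Sat_\IW M')$ is free and generated in degree $0$. Its degree $0$ part is $\Hom_\bG(M,M')$. Hence
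\[
\Hom_\bG(M,M')\cong\Hom_{\Sm(\Gr)}(\Sat_\IW M,\Sat_\IW M').
\]
By Proposition \ref{loc}(1), the right side can be computed on $\Gr^\varpi$. By (2), only $\Fl_\lambda$ contributes.
\end{proof}

\begin{prop}\label{match}
For $\nu\in(W\bx\lambda)\cap\bX_{++}$, we have $\Psi_\lambda(\sT_\nu)\cong\cE_\nu$ in $\Sm(\Fl_\lambda)$.
\end{prop}
\begin{proof}
Put $\cT=\Psi_\lambda(\sT_\nu)$. Both $\cT$ and $\cE_\nu$ are $\cN$-filtered. Their endomorphism rings in $\Sm(\Fl_\lambda)$ are local, by Proposition \ref{ff}(3) for the first, and by Lemma \ref{local} and Proposition \ref{inflation} for the second.

The inclusion $\Delta_\nu\to\sT_\nu$ gives a non-zero map $u:\cD_\nu\cong\Psi_\lambda\Delta_\nu\to\cT$, and adjunction gives $u':\cD_\nu\to\cE_\nu$. Both come from distinguished triangles whose third terms are $\cD$-filtered. By Lemma \ref{filt}(1), there are $f:\cT\to\cE_\nu$ and $g:\cE_\nu\to\cT$ with $fu=u'$ and $gu'=u$. In particular $u'\ne0$. Since $(1-gf)u=0$ and $(1-fg)u'=0$, neither $1-gf$ nor $1-fg$ is invertible. By locality, $gf$ and $fg$ are invertible.
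\end{proof}

Thus $\Tilt_\lambda(\bG)$ and $\cM_\lambda|_{\delta=\ell}$ embed fully faithfully in $\Sm(\Fl_\lambda)$, and by (P2) they have the same essential image. We obtain equivalences
\begin{equation}\label{equiv}
\cM_\lambda|_{\delta=\ell}\xrightarrow{\ \sim\ }\Tilt_\lambda(\bG),\qquad\cE_\nu\mapsto\sT_\nu.
\end{equation}
We transport the action of $\cS|_{\delta=\ell}$ along them. A $1$-morphism $E\in\cS(\lambda,\mu)$ then acts by a functor $\Theta_E:\Tilt_\lambda(\bG)\to\Tilt_\mu(\bG)$, with a natural isomorphism
\begin{equation}\label{theta}
\Psi_\mu(\Theta_EV)\cong\Psi_\lambda(V)\star E.
\end{equation}

\subsection{Translation functors and fixed points}
\begin{prop}\label{trans}
For all $\lambda,\mu\in\Lambda$, the $1$-morphism $\cB_\lambda^\mu$ acts on $\Tilt_\lambda(\bG)$ by a functor isomorphic to $T_\lambda^\mu$.
\end{prop}
\begin{proof}
Let $\gamma$ be as in \eqref{transl}, and let $\cK$ be the kernel on $\Gr\times\Gr$ attached to $\Sat(\sT_{\gamma+\rho^\vee})$. Say that $(gL_0,g'L_0)$ has \emph{relative position} $\eta$ if $\eta$ is dominant and $g^{-1}g'L_0\in\Gr^\eta$. By Theorem \ref{satake}(1), $\cK$ is supported on the pairs of relative position $\eta\le\gamma$. On the pairs of relative position $\gamma$, it is equivariantly isomorphic to $\underline\O[d_\gamma]$.

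We compute the restriction of $\cK$ to $\Fl_\lambda\times\Fl_\mu$. By the Bruhat decomposition, every $\mathcal G$-orbit there contains a point $(L_\lambda,L_{\mu'})$ with $\mu'\in W\bx\mu$. The relative position $\eta$ of this point is the dominant conjugate of $\mu'-\lambda$. If $\eta\le\gamma$, then
\[
\|\mu'-\lambda\|=\|\eta\|\le\|\gamma\|=\|\mu-\lambda\|,
\]
so $\mu'\in W_\lambda\bx\mu$ by Lemma \ref{dist}. The point therefore lies in the orbit $\cZ$ of $(L_\lambda,L_\mu)$. On $\cZ$ the relative position is $\gamma$. Consequently there are $\Gm$-equivariant isomorphisms
\begin{equation}\label{kernel}
(i_\lambda\times i_\mu)^*\cK\cong\underline\O_{\cZ}[d_\gamma]\cong\cK(\cB_\lambda^\mu)[d_\gamma].
\end{equation}

Let $V\in\Tilt_\lambda(\bG)$ and $F=\Sat_\IW(V)$. In $\Sm(\Fl_\mu)$ we have isomorphisms, natural in $V$,
\begin{align*}
\Psi_\mu(T_\lambda^\mu V)[d_\mu]&\cong i_\mu^*\Sat_\IW(V\otimes\sT_{\gamma+\rho^\vee})\\
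&\cong i_\mu^*p_{2*}(p_1^*F\otimes\cK)\\
&\cong p_{2*}\big(p_1^*i_\lambda^*F\otimes(i_\lambda\times i_\mu)^*\cK\big)\\
&\cong(\Psi_\lambda(V)\star\cB_\lambda^\mu)[d_\lambda+d_\gamma].
\end{align*}
The first follows from Proposition \ref{ff}(2), and the second from Theorem \ref{satake}. The third is Proposition \ref{loc}(2) for $p_2$, together with the vanishing of $F$ on the other components of $\Gr^\varpi$. The fourth is \eqref{kernel}. Since $d_\lambda+d_\gamma-d_\mu$ is even and $\Psi_\mu$ is fully faithful on tilting modules, the claim follows from \eqref{theta}.
\end{proof}

\subsection{Exactness}
\begin{prop}\label{adm}
For every $E\in\cS(\lambda,\mu)$, the functor $\Theta_E$ is admissible.
\end{prop}
\begin{proof}
Choose a tilting resolution $\Delta_\nu\to V^\bullet$ in $\Rep_\lambda(\bG)$, as in (R3). It is spliced from short exact sequences
\[
0\to Z^k\to V^k\to Z^{k+1}\to0,\qquad Z^0=\Delta_\nu,
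\]
of modules with Weyl filtrations. On such modules, consider the contravariant functor
\[
\mathsf H(M)=\Hom_{\Sm(\Fl_\mu)}(\Psi_\lambda(M)\star E,\cN_\kappa).
\]
By Proposition \ref{ff}(1) and Lemma \ref{filt}, it takes free values and preserves short exact sequences. So the cohomology of $\mathsf H(V^\bullet)$ is the free module $\mathsf H(\Delta_\nu)$, in degree $0$. On the other hand, \eqref{theta} and Proposition \ref{ff}(3) identify $\mathsf H(V^\bullet)$ with $\Hom_\bG(\Theta_EV^\bullet,\nabla_\kappa)$. By (R1), this complex computes $\RHom(\Theta_E\Delta_\nu,\nabla_\kappa)$.

For $\RHom(\Delta_\kappa,\Theta_E\nabla_\nu)$, argue in the same way with a left tilting resolution of $\nabla_\nu$ and the functor $\Hom_\Sm(\cD_\kappa,\Psi_\lambda(-)\star E)$ on modules with good filtrations.
\end{proof}

Lemma \ref{extend} now extends the action from tilting modules to all representations, over any $A$. Together with \eqref{equiv} and Proposition \ref{trans}, this proves our main result.

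\begin{thm}\label{main}
Let $\ell$ be any prime, and let $A$ be any commutative noetherian $\O$-algebra. There is an $\O$-linear right action of the $2$-category $\cS|_{\delta=\ell}$ on the blocks $\Rep_\lambda(\bG_A)$, $\lambda\in\Lambda$, by exact $A$-linear functors, with the following properties.
\begin{enumerate}
\item For all $\lambda,\mu\in\Lambda$, the $1$-morphism $\cB_\lambda^\mu$ acts by the translation functor $T_\lambda^\mu$.
\item For $A=\O$, the action preserves modules with Weyl filtrations and modules with good filtrations.
\item There are equivalences $\cM_\lambda|_{\delta=\ell}\cong\Tilt_\lambda(\bG)$, sending $\cE_\nu$ to $\sT_\nu$, which intertwine convolution with the action.
\end{enumerate}
\end{thm}

\subsection{Analysis of morphisms}\label{s:mor}
We now specialise to the setting of \cite{ci}. Let $\ell>h$ and let $\lambda\in\Lambda$ be regular. As in that paper, we assume for simplicity that $\Phi$ is irreducible, with highest root $\widetilde\alpha$; let $s_0$ be the element of $S\setminus\Wf$. For each $s\in S$, choose $\mu_s\in\Lambda$ with stabiliser $\{1,s\}$ \cite[\S II.6.3]{jan}, and put
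\[
T^s=T_\lambda^{\mu_s},\qquad T_s=T_{\mu_s}^\lambda,\qquad\theta_s=T_sT^s.
\]

Let $\cH$ be the diagrammatic Hecke category \cite{ew} over $\O$ for the \emph{loop realisation} of \cite[\S4.2]{ci}. Its polynomial ring $R$ is freely generated by the finite simple roots and $\delta$, and $\alpha_{s_0}=\delta-\widetilde\alpha$. Setting $\delta=0$ gives the \emph{standard realisation}. By \cite[\S4.3]{ci}, which builds on \cite[\S10]{rw}, $\cH$ is monoidally equivalent to the category of $\mathcal I\rtimes\Gamma$-equivariant parity complexes on $\Fl$. (The isogeny $G_{\mathrm{sc}}\to G$ is harmless here, as its degree is prime to $\ell$.) The equivalence sends $B_s$ to $\cB_s[1]$ and identifies $R$ with $H^\bullet_{\mathcal I\rtimes\Gamma}(\pt)$. We normalise the generators in \eqref{infl} so that the two meanings of $\delta$ agree.

A diagram between expressions of lengths $m$ and $m'$ has degree congruent to $m+m'$ modulo $2$. It therefore defines a morphism of even degree between the corresponding objects $\cB_{\underline w}$. This gives a monoidal functor
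\[
\cH\to\cS(\lambda,\lambda)|_{\delta=\ell},\qquad B_{\underline w}\langle n\rangle\mapsto\cB_{\underline w},
\]
and hence an action of $\cH$ on $\Rep_\lambda(\bG_A)$. Since $\cB_s\cong\cB_\lambda^{\mu_s}\star\cB_{\mu_s}^\lambda$, the object $B_s$ acts by $\theta_s$.

\begin{prop}\label{adj}
There are counit--unit pairs $(\varepsilon_s,\eta_s):T_s\dashv T^s$ and $(\psi_s,\varphi_s):T^s\dashv T_s$ such that the two dots of colour $s$ act by $\varepsilon_s$ and $\varphi_s$, and the two trivalent vertices act by $T_s\eta_sT^s$ and $T_s\psi_sT^s$.
\end{prop}
\begin{proof}
Convolution with $\cB_\lambda^{\mu_s}$ is $q_{s*}$, and convolution with $\cB_{\mu_s}^\lambda$ is $q_s^*$. As $q_s$ is a $\mathbb P^1$-bundle, we have $q_s^*\dashv q_{s*}\dashv q_s^*[2]$. The units and counits are compatible with base change and the projection formula, hence with convolution on the left. Evaluating them on identity $1$-morphisms gives two adjunctions in $\cS$.

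The first adjunction yields a counit $\cB_s\to\mathbf 1$ and a comultiplication $\cB_s\to\cB_s\star\cB_s$. By the double leaves theorem \cite[\S6]{ew}, the morphism spaces containing these maps are free of rank one over $\O$, generated by a dot and by a trivalent vertex. So our maps are $a$ times the dot and $b$ times the trivalent vertex, for some $a,b\in\O$. Both pairs satisfy the counit axiom, whence $ab=1$. After rescaling the adjunction, $a=b=1$. The same argument applies to the unit $\mathbf 1\to\cB_s[2]$ and the multiplication $\cB_s\star\cB_s[2]\to\cB_s$ coming from the second adjunction. Now apply Theorem \ref{main}.
\end{proof}

\begin{prop}\label{sharp}
Suppose that the diagrammatic category for the standard realisation acts on $\Rep_\lambda(\bG_A)$, with $B_s$ acting by $\theta_s$, and with the dots acting by a counit for $T_s\dashv T^s$ and a unit for $T^s\dashv T_s$. Then $\ell=0$ in $A$.
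\end{prop}
\begin{proof}
Let $M=A\otimes\Delta_\lambda$. In either realisation, the composite $\mathbf 1\to B_s\to\mathbf 1$ of the two dots is $\alpha_s$. For $s\ne s_0$ we have $T^sM=0$, so the finite roots act on $M$ by zero. Hence the composite for $s=s_0$ acts on $M$ by $\ell$ in our action, and by $0$ in the supposed one.

Any two counits for $T_s\dashv T^s$ differ by an automorphism of $T^s$, and so do any two units for $T^s\dashv T_s$. The module $T^{s_0}M=A\otimes\Delta_{\mu_{s_0}}$ has automorphism group $A^\times$. So the two composites differ by a unit of $A$, and $\ell$ annihilates the free $A$-module $M$.
\end{proof}

In summary, we have proved the following. For $A=\bk$, parts (1) and (2) are the main theorem of \cite{ci}.

\begin{thm}\label{final}
Let $\ell>h$, let $\lambda$ be regular, and let $A$ be any commutative noetherian $\O$-algebra. There is a monoidal right action of $\cH$ on $\Rep_\lambda(\bG_A)$ in which:
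\begin{enumerate}
\item every shift of $B_s$ acts by the wall-crossing functor $\theta_s$;
\item the dots and trivalent vertices act through adjunctions, as in Proposition \ref{adj};
\item the null root $\delta$ acts by $\ell$.
\end{enumerate}
The standard realisation admits an action satisfying (1) and (2) if and only if $\ell=0$ in $A$.
\end{thm}

\section{Andersen and Jantzen filtrations}\label{sec:fil}

\subsection{Intersection forms}
The \emph{divisor polynomial} of a matrix over $\O$ is $\sum_iv^{a_i}$, where the $\ell^{a_i}$ are its non-zero elementary divisors. For a homogeneous matrix over $\K[\delta]$, we make the same definition with $\delta$ in place of $\ell$. The divisor polynomial of a pairing between free modules of finite rank can be computed from its Gram matrix on any finite generating sets.

For a tilting module $V$, let $a_\nu(V)$ be the divisor polynomial of the pairing
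\begin{equation}\label{andform}
\Hom(\Delta_\nu,V)\times\Hom(V,\nabla_\nu)\to\Hom(\Delta_\nu,\nabla_\nu)\cong\O.
\end{equation}
Its coefficients are the dimensions of the layers of Andersen's filtration \cite{an97}. It is additive in $V$, and its constant term is the multiplicity of $\sT_\nu$ in $V$. Indeed, two maps which pair to a unit lift, by (R1) and (R2), to maps $\sT_\nu\to V\to\sT_\nu$ with invertible composite.

On the geometric side, the \emph{local intersection form} of $\cE\in\cM_\lambda$ at $\nu$ is the pairing
\begin{equation}\label{intform}
\Hom^\bullet(\cD_\nu,\cE)\times\Hom^\bullet(\cE,\cN_\nu)\to\Hom^\bullet(\cD_\nu,\cN_\nu)=\O[\delta].
\end{equation}
It has the same matrix as the natural map $j_\nu^!\cE\to j_\nu^*\cE$.

\begin{prop}\label{forms}
Let $\ell$ and $\lambda$ be arbitrary. If $\cE$ corresponds to $V$ under \eqref{equiv}, then \eqref{andform} is isomorphic to the specialisation of \eqref{intform} at $\delta=\ell$.
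\end{prop}
\begin{proof}
By Proposition \ref{ff} and the proof of Proposition \ref{inflation}, both pairings are identified with composition in $\Sm(\Fl_\lambda)$.
\end{proof}

\subsection{Hard Lefschetz}
We return to the setting of \S\ref{s:mor}, with $\O=\Z_\ell$. For $w\in\fW$, we abbreviate the subscript $w\bx\lambda$ to $w$. Let $n_{y,x}\in\Z[v]$ be the antispherical Kazhdan--Lusztig polynomials, normalised as in \cite{so}: thus $n_{x,x}=1$, and $n_{y,x}\in v\Z[v]$ for $y\ne x$.

Let $\IC_x$ be the intersection cohomology complex of $\K\otimes\cL_x$ on $\Fl$. We recall two facts about these complexes, which follow from the decomposition theorem; see \cite{ab} and \cite[\S11]{rw}. First, $\IC_x$ is even up to a shift, and the coefficient of $v^j$ in $n_{y,x}$ is the dimension of its stalk at $y$ in degree $-j-\dim X_y$. Second, if $\underline w$ is a reduced expression of $w\in\fW$, then $\K\otimes\cE(\underline w)$ is a direct sum of shifts of the $\IC_x$ with $x\le w$. The total multiplicities $m_x$ are computed in the antispherical module, so they do not depend on $\ell$, and $m_w=1$.

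The next lemma is an instance of the fundamental example of Bernstein--Lunts \cite[\S14]{bl}. Its use for Andersen filtrations follows Soergel's treatment of category $\mathcal O$ in \cite{so2}.

\begin{lem}\label{hl}
The local intersection form of $\IC_x$ at $y$, taken over $\K[\delta]$, has divisor polynomial $n_{y,x}$.
\end{lem}
\begin{proof}
We may assume that $y<x$. Let $Y$ be the usual affine transverse slice to $X_y$ in $\overline{X_x}$ \cite{kl}. It is the intersection of $\overline{X_x}$ with the orbit of $y$ under
\[
\{g\in G_{\mathrm{sc}}(\F[t^{-1}]):g(\infty)\in U\}.
\]
Since $y\in\fW$, the group $U$ fixes $y$. Hence $\Gamma$ contracts $Y$ to $y$. The complex $\cG=\IC_x|_Y[-\dim X_y]$ is a pure equivariant perverse sheaf. If $\iota$ is the inclusion of $y$ in $Y$, the intersection form has the same matrix as the map of free $\K[\delta]$-modules
\begin{equation}\label{costalk}
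H^\bullet_\Gamma(\iota^!\cG)\to H_\Gamma^\bullet(Y,\cG)\cong H^\bullet_\Gamma(\iota^*\cG).
\end{equation}
Here the isomorphism comes from the contraction.

Put $M=H^\bullet_\Gamma(Y\setminus\{y\},\cG)$. Homogeneous Noether normalisation gives a finite equivariant map $\phi:Y\to\mathbb A^r$ with $\phi^{-1}(0)=\{y\}$, where $\Gamma$ acts on $\mathbb A^r$ through a single weight $a\neq0$. The map
\[
g:[(\mathbb A^r\setminus0)/\Gamma]\to\mathbb P^{r-1}
\]
is a gerbe with finite stabilisers. As $\K$ has characteristic $0$, the complex $g^*g_*\phi_*\cG$ is the summand of $\phi_*\cG$ on which the stabilisers act trivially. So $g_*\phi_*\cG[-1]$ is a pure perverse sheaf on $\mathbb P^{r-1}$, and its cohomology in degree $n$ is $M^{n-1}$. The hyperplane class acts by a non-zero multiple of $\delta$. Thus $M$ is finite dimensional, and the hard Lefschetz theorem \cite[Thm.~5.4.10]{bbd} gives
\[
\delta^k:M^{-k-1}\xrightarrow{\ \sim\ }M^{k-1}\qquad(k\ge0).
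\]
Consequently $M$ is a direct sum of modules $\K[\delta]/(\delta^j)$, each generated in degree $-j$.

Since $M$ is a torsion module, the long exact sequence of the pair $(Y,Y\setminus\{y\})$ shows that \eqref{costalk} is injective with cokernel $M$. Its source lies in positive degrees, and its target is generated in negative degrees. Hence $M/\delta M$ is the ordinary stalk $H^\bullet(\iota^*\cG)$, and no elementary divisor is a unit. So the number of elementary divisors equal to $\delta^j$ is $\dim H^{-j}(\iota^*\cG)$, as required.
\end{proof}

\begin{thm}\label{andersen}
Fix $\Phi$ and $w\in\fW$. For all sufficiently large $\ell$, all regular $\lambda\in\Lambda$, and all $y\in\fW$, we have $a_y(\sT_w)=n_{y,w}$.
\end{thm}
\begin{proof}
Only $y\le w$ needs to be considered. Fix reduced expressions $\underline w$ and $\underline y$. We first find a Gram matrix for the intersection form of $\cE(\underline w)$ at $y$ which does not depend on $\ell$.

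The Bott--Samelson objects of $\cH$ and their morphisms are defined over $\Z'=\Z[1/h!]$. Over this ring, let $f_i:B_{\underline y}\to B_{\underline w}$ and $g_j:B_{\underline w}\to B_{\underline y}$ be double leaves bases for the left action of polynomials. By the double leaves theorem, $g_jf_i$ equals $c_{ij}\cdot\id$ for a polynomial $c_{ij}$, modulo morphisms which factor through shorter expressions. Let $\overline c_{ij}\in\Z'[\delta]$ be obtained from $c_{ij}$ by setting the finite simple roots equal to zero.

Now apply $\cE_1\star(-)$. This functor is surjective on the spaces $\Hom^\bullet$ between Bott--Samelson objects. Indeed, modulo $(\ell,\delta)$ this follows from the description of the antispherical category in \cite[\S11]{rw}, and Nakayama's lemma applies by (P1). The maps
\begin{align*}
\Hom^\bullet(\cE(\underline y),\cE(\underline w))&\to\Hom^\bullet(\cD_y,\cE(\underline w)),\\
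\Hom^\bullet(\cE(\underline w),\cE(\underline y))&\to\Hom^\bullet(\cE(\underline w),\cN_y)
\end{align*}
are also surjective, by (P1). The finite simple roots act on $\cE_1$ by zero, because $\cE_1\star\cB_s=0$ for $s\ne s_0$. Finally, $\cE(\underline u)$ vanishes on $X_y$ when $\underline u$ is shorter than $\underline y$. So the images of the $f_i$ and $g_j$ generate the two $\O[\delta]$-modules in \eqref{intform}, and their Gram matrix is $C=(\overline c_{ij})$.

By Lemma \ref{hl}, the divisor polynomial of $C$ over $\K[\delta]$, and hence over $\mathbb Q[\delta]$, is $\sum_xm_xn_{y,x}$. Choose invertible matrices over $\mathbb Q[\delta]$ which put $C$ in Smith normal form. For large $\ell$ they are invertible over $\Z_{(\ell)}[\delta]$, and we may set $\delta=\ell$. Let $V$ be the tilting module corresponding to $\cE(\underline w)$. Proposition \ref{forms} gives
\[
a_y(V)=\sum_{x\le w}m_xn_{y,x}
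\]
for all $y$, once $\ell$ is large. Taking constant terms, we find $V\cong\bigoplus_x\sT_x^{\oplus m_x}$. Since $m_w=1$, the theorem follows by induction on $w$.
\end{proof}

\subsection{Weyl modules}
Let $c$ be a generator of $\Hom(\Delta_y,\nabla_y)$. The \emph{Jantzen filtration} of $\bk\otimes\Delta_y$ consists of the images $J_y^j$ of the submodules $c^{-1}(\ell^j\nabla_y)$, for $j\ge0$ \cite[Ch.~II.8]{jan}. We compare it with the Andersen filtration; for comparisons of this kind in other settings, see \cite{ak,ku}.

Put $N=|\Phi_+|$. For $x\in\fW$, write $x\bx\lambda=\nu_x+\ell\kappa_x$, where $0<\langle\alpha,\nu_x\rangle<\ell$ for all simple roots $\alpha$. Define $\widehat x\in\fW$ by
\[
\widehat x\bx\lambda=w_0\nu_x+\ell(\kappa_x+2\rho^\vee).
\]
Neither the dominant coweight $\kappa_x$ nor the element $\widehat x$ depends on $\ell$ or $\lambda$. In the next two lemmas we fix $x\le y$ in $\fW$ and put $Q=\sT_{\widehat x}$. The lower bounds on $\ell$ depend only on $\Phi$, $x$ and $y$.

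\begin{lem}\label{proj}
For large $\ell$, the map $c_*:\Hom(Q,\Delta_y)\to\Hom(Q,\nabla_y)$ has divisor polynomial $\sum_j[J_y^j/J_y^{j+1}:\sL_x]\,v^j$.
\end{lem}
\begin{proof}
By the strong linkage principle, the simple subquotients of $\Delta_y$ and $\nabla_y$ are among the $\sL_{x'}$ with $x'\le y$. Take $\ell\ge2h-2$ so large that $\kappa_{x'}+\rho^\vee\in\Lambda$ for all such $x'$. The simple modules $L(\kappa_{x'})$ of highest weights $\kappa_{x'}$ are then tilting.

By \cite[\S II.E.9]{jan}, we have $\bk\otimes Q\cong P\otimes L(\kappa_x)^{(1)}$, where the restriction of $P$ to the Frobenius kernel is the projective cover of the simple module of highest weight $\nu_x-\rho^\vee$. Apply Steinberg's tensor product theorem and the Lyndon--Hochschild--Serre spectral sequence. They show that $\Ext^n_\bG(Q,\sL_{x'})$ vanishes if $\nu_{x'}\ne\nu_x$, and equals $\Ext^n_{\bG_\bk}(L(\kappa_x),L(\kappa_{x'}))$ otherwise. So it is $\bk$ if $n=0$ and $x'=x$, and is zero in all other cases.

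By d\'evissage and Nakayama's lemma, $\Hom(Q,-)$ is therefore exact on subquotients of $\Delta_y$ and $\nabla_y$. On those killed by $\ell$, its dimension is the multiplicity of $\sL_x$. Thus $[J_y^j:\sL_x]$ is the dimension of the image of $c_*^{-1}(\ell^j\Hom(Q,\nabla_y))$ in $\bk\otimes\Hom(Q,\Delta_y)$. This is the number of elementary divisors of $c_*$ which are divisible by $\ell^j$.
\end{proof}

\begin{lem}\label{trace}
For large $\ell$, the composition pairing
\[
\Hom(\Delta_y,Q)\times\Hom(Q,\Delta_y)\to\End(\Delta_y)=\O
\]
is $\ell^N$ times a perfect pairing.
\end{lem}
\begin{proof}
Let $\St=\Delta_{\ell\rho^\vee}$ be the Steinberg module, which is tilting of rank $\ell^N$. The coweight $\widehat x\bx\lambda-\ell\rho^\vee$ is dominant; let $V$ be the indecomposable tilting module with this highest weight. Then $Q$ is a summand of $\St\otimes V$. The pairing is additive in $Q$, so it suffices to treat $\St\otimes V$.

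The module $M=\Delta_y\otimes V^*$ has a Weyl filtration. Its factors $\Delta_\nu$ satisfy $\langle\widetilde\alpha,\nu\rangle\le b\ell$, for a constant $b$ independent of $\ell$ and $\lambda$. Those in the block of $\St$ have $\nu=\ell\eta$ with $\eta\in\bX_{++}$, and
\[
\bk\otimes\Delta_{\ell\eta}\cong(\bk\otimes\St)\otimes(\bk\otimes\Delta_\eta)^{(1)}
\]
by \cite[\S II.3.19]{jan}. If $\ell\ge b$, then $\eta\in\Lambda$, so this module is simple and $\Delta_{\ell\eta}\cong\nabla_{\ell\eta}$. By (R1), $M$ is then a direct sum of copies of $\St$ and a module with no non-zero maps to or from $\St$. Hence the pairing
\[
\Hom(M,\St)\times\Hom(\St,M)\to\End(\St)=\O
\]
is perfect.

Let $f:\Delta_y\to\St\otimes V$ and $g:\St\otimes V\to\Delta_y$ correspond by adjunction to $f':M\to\St$ and $g':\St\to M$. Then $\tr(gf)=\tr(f'g')$. Viewing $gf$ and $f'g'$ as scalars, we get
\[
\rk(\Delta_y)\cdot gf=\ell^N\cdot f'g'.
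\]
Since $\lambda$ is regular, Weyl's dimension formula shows that $\rk(\Delta_y)\in\O^\times$.
\end{proof}

\begin{thm}\label{jantzen}
Fix $\Phi$ and $y\in\fW$. For all sufficiently large $\ell$, all regular $\lambda\in\Lambda$, and all $x\le y$ in $\fW$,
\[
\sum_{j\ge0}[J_y^j/J_y^{j+1}:\sL_x]\,v^j=v^Nn_{y,\widehat x}(v^{-1}).
\]
\end{thm}
\begin{proof}
Consider the maps
\[
\Hom(Q,\Delta_y)\xrightarrow{\ c_*\ }\Hom(Q,\nabla_y)\longrightarrow\Hom_\O(\Hom(\Delta_y,Q),\O),
\]
the second of which is induced by \eqref{andform}. The three modules are free of the same rank, since $\Rep(\bG_\K)$ is semisimple. By Lemma \ref{trace}, the composite is $\ell^N$ times an isomorphism. So if the second map has elementary divisors $\ell^{a_i}$, the first has elementary divisors $\ell^{N-a_i}$. By Theorem \ref{andersen}, $\sum_iv^{a_i}=n_{y,\widehat x}$ for large $\ell$. Lemma \ref{proj} completes the proof, as there are only finitely many $x\le y$.
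\end{proof}

\begin{rmk}
By \cite[Thm.~5.1]{so}, the right side in Theorem \ref{jantzen} is the inverse parabolic Kazhdan--Lusztig polynomial $m^{y,x}$. Only finitely many alcoves contain restricted weights. Hence a single lower bound on $\ell$, depending only on $\Phi$, serves for all Weyl modules with regular restricted highest weight.
\end{rmk}

\begin{thebibliography}{BGMRR}

\bibitem[AS]{as} P.~N. Achar and P.~Sobaje, \emph{Steinberg quotients and Smith--Treumann localization}, arXiv:2606.21697.

\bibitem[An1]{an87} H.~H. Andersen, \emph{Jantzen's filtrations of Weyl modules}, Math. Z. \textbf{194} (1987).

\bibitem[An2]{an97} H.~H. Andersen, \emph{Filtrations and tilting modules}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{30} (1997).

\bibitem[AK]{ak} H.~H. Andersen and M.~Kaneda, \emph{Filtrations on $G_1T$-modules}, Proc. London Math. Soc. (3) \textbf{82} (2001).

\bibitem[AB]{ab} S.~Arkhipov and R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. \textbf{170} (2009).

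\bibitem[BBD]{bbd} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BF]{bf} P.~Belkale and N.~Fakhruddin, \emph{Weights of KZ motives and quantum groups}, arXiv:2610.26774.

\bibitem[BL]{bl} J.~Bernstein and V.~Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem[BGMRR]{bgmrr} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche, and L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[BR]{br} R.~Bezrukavnikov and S.~Riche, \emph{Hecke action on the principal block}, Compos. Math. \textbf{158} (2022).

\bibitem[Ci]{ci} J.~Ciappara, \emph{Hecke category actions via Smith--Treumann theory}, Compos. Math. \textbf{159} (2023). Section numbers refer to arXiv:2103.07091.

\bibitem[EL]{el} B.~Elias and I.~Losev, \emph{Modular representation theory in type $A$ via Soergel bimodules}, arXiv:1701.00560.

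\bibitem[EW]{ew} B.~Elias and G.~Williamson, \emph{Soergel calculus}, Represent. Theory \textbf{20} (2016).

\bibitem[GG]{gg} R.~Gordon and E.~L. Green, \emph{Graded Artin algebras}, J. Algebra \textbf{76} (1982).

\bibitem[Ja]{jan} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[JMW]{jmw} D.~Juteau, C.~Mautner, and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[KL]{kl} D.~Kazhdan and G.~Lusztig, \emph{Schubert varieties and Poincar\'e duality}, Proc. Sympos. Pure Math. \textbf{36}, Amer. Math. Soc., 1980.

\bibitem[K\"u]{ku} J.~K\"ubel, \emph{From Jantzen to Andersen filtration via tilting equivalence}, Math. Scand. \textbf{110} (2012).

\bibitem[LL]{ll} S.~Leslie and G.~Lonergan, \emph{Parity sheaves and Smith theory}, J. Reine Angew. Math. \textbf{777} (2021).

\bibitem[Lo]{lo} I.~Losev, \emph{On modular Soergel bimodules, Harish-Chandra bimodules, and category $\mathcal O$}, arXiv:2302.05782.

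\bibitem[MV]{mv} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. (2) \textbf{166} (2007).

\bibitem[RW1]{rw} S.~Riche and G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque \textbf{397} (2018).

\bibitem[RW2]{st} S.~Riche and G.~Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{136} (2022).

\bibitem[Sh]{sh} P.~Shan, \emph{Graded decomposition matrices of $v$-Schur algebras via Jantzen filtration}, Represent. Theory \textbf{16} (2012).

\bibitem[So1]{so} W.~Soergel, \emph{Kazhdan--Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory \textbf{1} (1997).

\bibitem[So2]{so2} W.~Soergel, \emph{Andersen filtration and hard Lefschetz}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[Tr]{tr} D.~Treumann, \emph{Smith theory and geometric Hecke algebras}, Math. Ann. \textbf{375} (2019).

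\bibitem[Vu]{vu} T.~Vu, \emph{Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category}, arXiv:2606.26331.

\bibitem[Wi]{wi} G.~Williamson, \emph{Modular representations and reflection subgroups}, Current Developments in Mathematics 2019; arXiv:2001.04569.

\end{thebibliography}

\end{document}
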